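\documentclass[10pt,journal,twocolumn]{IEEEtran}

\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[cmex10]{amsmath}
\usepackage{cite}
\usepackage{url}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\GF}[1]{\mathrm{GF}(#1)}
\newcommand{\RS}[2]{\mathcal{RS}(#1,#2)}
\newcommand{\tGS}{\tau_{\mathrm{GS}}}
\newcommand{\rw}{\mathbf{r}}
\newcommand{\sw}{\mathbf{r}^{\ast}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\col}{col}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{problem}{Problem}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{note}{Note}

\begin{document}
\title{Decoding Reed--Solomon Codes in\\ Characteristic Two Is Hard Just Beyond\\ the Guruswami--Sudan Radius}
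\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Guruswami--Sudan algorithm decodes every $(n,k)$ Reed--Solomon code
in polynomial time up to the radius $n-\sqrt{n(k-1)}$. In large
characteristic, this radius was recently extended to capacity. In
characteristic two, lists can be superpolynomial, but this leaves open
whether a single close codeword can be found efficiently. This article
shows that it cannot, unless the randomized Exponential Time Hypothesis
fails. For every $\gamma>0$, there are full-length codes over $\GF{2^m}$
of rate tending to $1/4$, and radii at most $n^{1/2+\gamma}$ above the
Guruswami--Sudan radius, for which deciding whether a close codeword
exists takes time $n^{\Omega(\log n)}$. An excess of
$\sqrt n\,(\log n)^{O(1)}$ already rules out polynomial time. The bound
$n^{\Omega(\log n)}$ also holds at every rate $R$ and every constant gap
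$\varepsilon<\min\{R,(1-R)/3\}$ to capacity, over fields of polynomial
size. The proof rests on a Key Equation that identifies all codewords
near one particular word with quadratic functions.
\end{abstract}

\begin{IEEEkeywords}
Bounded-distance decoding, Exponential Time Hypothesis (ETH),
Guruswami--Sudan algorithm, Johnson radius, Key Equation, quadratic
forms, Reed--Solomon codes.
\end{IEEEkeywords}

\section{Introduction}

\IEEEPARstart{S}{ince} 1999, the benchmark for decoding an $(n,k)$
Reed--Solomon code has been the Johnson radius
\begin{equation}\label{eq_GS}
\tGS=n-\sqrt{n(k-1)}.
\end{equation}
Building on~\cite{Sudan}, Guruswami and Sudan~\cite{GS} showed how to
list all codewords at distance less than $\tGS$ in polynomial time.
K\"otter~\cite{Koetter}, Roth and Ruckenstein~\cite{RR},
Alekhnovich~\cite{Alekhnovich} and Zeh, Gentner and Augot~\cite{ZGA},
among others, lowered the cost of this approach. The last of these works
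does so by turning the interpolation step into a system of Key
Equations. None of them enlarges the radius. In 2026, Brakensiek, Chen,
Putterman, Zhang and Zheng~\cite{BCPZZ} gave a decoder that reaches
capacity, i.e., the radius $n-k-\varepsilon n$ for every fixed
$\varepsilon>0$, when the characteristic is large. Characteristic
greater than $k$ suffices, and the time is polynomial in the field size
(see~\cite{Jeronimo,HKS}). Binary extension fields behave differently.
After the low-rate examples of~\cite{BKR}, Zhu~\cite{Zhu} and Alrabiah,
Goyal and Guruswami~\cite{AGG} found $n^{\Omega(\log n)}$ codewords in a
ball of radius $\tGS+o(n)$ at rate $1/4$. Independent work of Dao,
Kominers, Thaler and Zheng with the same conclusion is reported
in~\cite{AGG}.

A long list cannot be printed quickly. However, this does not prevent a
decoder from returning one close codeword, or from reporting that there
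is none. For this task, called bounded-distance decoding, the known
lower bounds lie far from $\tGS$. Guruswami and Vardy~\cite{GV} proved
NP-hardness at radius $n-k-1$, and Gandikota, Ghazi and
Grigorescu~\cite{GGG} reached $n-k-\Omega(\log n/\log\log n)$. Cheng and
Wan~\cite{CW07,CW10} gave reductions from the discrete logarithm
problem, including one at $2/3+\varepsilon$ of the minimum distance for
rates tending to one. At a fixed rate in $(0,1)$, all these radii are
$n-k-o(n)$. To our knowledge, no hardness result was known at a constant
gap to capacity.

In this paper, we move the lower bound down to $\tGS+o(n)$. We assume
the randomized Exponential Time Hypothesis and prove two results.
\begin{enumerate}
\item For every $\gamma>0$, bounded-distance decoding of an explicit
family of full-length codes over $\GF{2^m}$, with $k/n\to1/4$ and radius
at most $\tGS+n^{1/2+\gamma}$, takes time $n^{\Omega(\log n)}$. For a
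second family, with radius at most $\tGS+\sqrt n\,(\log_2 n)^{160}$, it
takes time $n^{\Omega(\log\log n)}$ (Theorem~\ref{theo_full}).
\item For every rate $R$ and every
$0<\varepsilon<\min\{R,(1-R)/3\}$, bounded-distance decoding at relative
radius $1-R-\varepsilon$ takes time $n^{\Omega(\log n)}$ over fields of
characteristic two and size $O(n^4)$ (Theorem~\ref{theo_rate}).
\end{enumerate}
Hence no polynomial-time decoder for all Reed--Solomon codes can improve
on~\eqref{eq_GS} by more than $\sqrt n\,(\log n)^{O(1)}$ errors.
Moreover, the condition on the characteristic in~\cite{BCPZZ} cannot be
dropped at any rate, even if only one codeword is wanted. Our reductions
take subexponential time, so they do not prove NP-hardness.

We start from the two recent list-size constructions. Zhu~\cite{Zhu}
matched the minimum-weight words of a BCH code with the codewords of
maximal agreement with the word $\alpha\mapsto\sqrt\alpha$; locator
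polynomials of such words were studied earlier in~\cite{ACS}. The idea
of composing a norm form with a linearized polynomial comes
from~\cite{AGG}. Mapping a dense ball at random onto the witnesses of a
hard problem is the strategy of Dumer, Micciancio and Sudan~\cite{DMS}.
Their reduction appends arbitrary linear checks to a code, which is not
possible for a fixed Reed--Solomon code. We therefore need two new
tools. The first is a Key Equation that describes \emph{all} codewords
near the square-root word, and not only the closest ones. The second is
a way to impose equations on these codewords by changing a few received
symbols.

Section~\ref{sec_defs} fixes the notation and states the complexity
assumption. The Key Equation is derived in Section~\ref{sec_KE}. In
Section~\ref{sec_family}, we construct many codewords near the
square-root word and show that they are rich enough to carry a truth
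assignment. Section~\ref{sec_full} contains the reduction for
full-length codes, and Section~\ref{sec_rate} extends it to all rates.
Open questions are collected in Section~\ref{sec_conclusion}.

\section{Definitions and Preliminaries}\label{sec_defs}

We write $[n]$ for $\{1,\dots,n\}$. Given $n$ distinct code locators in
a finite field, the Reed--Solomon code $\RS{n}{k}$ consists of the
evaluations of the polynomials of degree less than $k$. It has full
length if every field element is a locator. Words are indexed by the
locators, and $\agr(f,\rw)$ is the number of locators $\alpha$ with
$f(\alpha)=r_\alpha$.

\begin{problem}[Bounded-Distance Decoding]\label{prob_BDD}
Let a code $\RS{n}{k}$, a radius $\tau$ and a received word $\rw$ be
given. Decide whether $\agr(f,\rw)\geq n-\tau$ for some polynomial $f$
of degree less than $k$.
\end{problem}

All algorithms may be randomized and may err with probability $1/3$.

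\begin{hypothesis}[Randomized ETH~\cite{IPZ,Dell}]\label{hyp}
There is a constant $c_0>0$ such that no algorithm decides 3-SAT on $N$
variables in time $O(2^{c_0N})$.
\end{hypothesis}

Call a CNF formula \emph{sparse} if every clause has between one and
three literals and every variable occurs in at most three clauses. By
the sparsification lemma~\cite{IPZ} and the usual splitting of
variables~\cite{Tovey}, Hypothesis~\ref{hyp} implies the same statement
for sparse formulas, with a smaller constant.

From now on, $m=2h\geq4$ is even, $n=2^m$, $\F=\GF{n}$, and
$\K=\GF{2^h}$ is the subfield of index two. The traces from $\F$ and
from $\K$ to $\F_2$ are $\Tr$ and $\Tr_\K$. Subspaces, linear maps and
affine maps are understood over $\F_2$. We put
\begin{equation*}
G(x)=\prod_{\alpha\in\F}(x-\alpha)=x^n+x .
\end{equation*}
A prime on a polynomial denotes its formal derivative.

\begin{definition}[Quadratic Function and Polar Form]
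A function $g$ from a binary vector space to $\F_2$ is \emph{quadratic}
if it has degree at most two in the coordinates. Its \emph{polar form}
is the alternating bilinear form
\begin{equation*}
B_g(v,w)=g(v+w)+g(v)+g(w)+g(0).
\end{equation*}
The \emph{radical} of $B_g$ is $\{v: B_g(v,\cdot)=0\}$. The weight
$\wt(g)$ is the number of points at which $g=1$.
\end{definition}

We use three standard facts~\cite[Ch.~13 and~15]{MS} about a quadratic
function $g$ on a space of dimension $d$.
\begin{enumerate}
\item[Q1)] The rank of $B_g$ is an even number $2\rho$. There are
independent linear forms $\lambda_1,\dots,\lambda_{2\rho}$ such that $g$
differs by an affine function from
$\sum_{i=1}^{\rho}\lambda_i\lambda_{\rho+i}$. This sum has weight
$2^{d-1}-2^{d-1-\rho}$.
\item[Q2)] The mean of $(-1)^g$ has absolute value at most $2^{-\rho}$.
\item[Q3)] If $g\neq0$, then $\wt(g)\geq2^{d-2}$.
\end{enumerate}

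\begin{definition}[Boolean Polynomial]
A polynomial $g(x)=\sum_j g_jx^j\in\F[x]$ of degree less than $n$ is
\emph{Boolean} if it maps $\F$ into $\F_2$.
\end{definition}

We identify functions $\F\to\F_2$ with Boolean polynomials. Since
$g^2\equiv g \bmod G$, we have
\begin{equation}\label{eq_rot}
g_{2j\bmod(n-1)}=g_j^2,\qquad 0<j<n-1 .
\end{equation}
So the set of exponents of $g$ is closed under cyclic rotation of the
$m$ binary digits. The function $g$ is quadratic if and only if all its
exponents have at most two nonzero digits.

\begin{lemma}[Derivative and Polar Form]\label{lem_polar}
Let $g$ be a quadratic Boolean polynomial. Then $g'$ is an affine map on
$\F$, and
\begin{equation}\label{eq_polar}
B_g(v,w)=\Tr\big(w\,(g'(v)+g'(0))\big),\qquad v,w\in\F .
\end{equation}
\end{lemma}
\begin{IEEEproof}
We have $g'(x)+g'(0)=\sum_{j=1}^{m-1}g_{1+2^j}x^{2^j}$, which is linear.
Expanding the polar form gives
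\begin{equation*}
B_g(v,w)=\sum_{i\neq j}g_{2^i+2^j}\,w^{2^i}v^{2^j},
\end{equation*}
with $0\leq i,j<m$. By~\eqref{eq_rot}, the terms with a fixed $i$ add up
to $\big(w(g'(v)+g'(0))\big)^{2^i}$.
\end{IEEEproof}

\section{A Key Equation for the Square-Root Word}\label{sec_KE}

\subsection{Derivation of the Key Equation}
The \emph{square-root word} $\sw\in\F^n$ is defined by
$r^\ast_\alpha=\alpha^{n/2}=\sqrt\alpha$. Its Lagrange polynomial is
$x^{n/2}$. A polynomial $f$ agrees with $\sw$ at $\alpha$ exactly when
$\alpha$ is a root of
\begin{equation*}
Z_f(x)=f(x)^2+x .
\end{equation*}
Note that $Z_f'=1$. The agreement positions are thus roots of two
polynomials of degree about $n/2$, and comparing the two gives a
differential equation for $f$.

\begin{proposition}[Key Equation]\label{prop_KE}
Let $f\in\F[x]$ satisfy $\deg f\leq n/4$ and $\agr(f,\sw)\geq n/2-s$,
where $0\leq s<n/12$. Then
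\begin{equation}\label{eq_KE}
x^{n/2}+f(x)=f'(x)\cdot\big(f(x)^2+x\big).
\end{equation}
\end{proposition}
\begin{IEEEproof}
Write $U=x^{n/2}+f$ and $Z=Z_f$. Let $\Lambda(x)$ be the product of the
factors $x-\alpha$ over all agreement positions. Then $U=\Lambda T$ and
$Z=\Lambda M$ for nonzero polynomials $T$ and $M$ of degree at most $s$.
Hence $MU=TZ$. Since $U'=f'$ and $Z'=1$, differentiation gives
\begin{equation*}
M'U+Mf'=T'Z+T .
\end{equation*}
We multiply by $M$ and substitute $MU=TZ$ to get
\begin{equation}\label{eq_KEstep}
(MT)'\cdot Z=M\cdot(Mf'+T).
\end{equation}
The right-hand side has degree at most $n/4+2s$. On the other hand,
$\deg Z\geq n/2-s>n/4+2s$. So both sides of~\eqref{eq_KEstep} vanish.
Therefore $T=Mf'$ and $U=\Lambda Mf'=Zf'$.
\end{IEEEproof}

\subsection{Codewords and Quadratic Functions}

\begin{definition}[Associated Pair]
A polynomial $f\in\F[x]$ and a Boolean polynomial $g$ are
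\emph{associated} if $g\cdot Z_f=G$.
\end{definition}

The function $g$ marks the agreement positions of $f$. Its derivative
gives the values of $f$ at all other positions.

\begin{lemma}[Values of an Associated Codeword]\label{lem_values}
Let $f$ and $g$ be associated and let $\alpha\in\F$. If $g(\alpha)=1$,
then $Z_f(\alpha)=0$. If $g(\alpha)=0$, then $g'(\alpha)\neq0$ and
$Z_f(\alpha)=1/g'(\alpha)$. Moreover,
\begin{equation}\label{eq_wt}
\agr(f,\sw)=\wt(g)=\deg Z_f=n-\deg g .
\end{equation}
\end{lemma}
\begin{IEEEproof}
The first claim follows from $G(\alpha)=0$. The second follows from
$g'Z_f+g=1$, which is the derivative of $gZ_f=G$. As a divisor of $G$,
the polynomial $Z_f$ has $\deg Z_f$ distinct roots in $\F$. This
gives~\eqref{eq_wt}.
\end{IEEEproof}

The next lemma is one direction of the correspondence in~\cite{Zhu}. We
include its short proof.

\begin{lemma}[Codewords from Light Functions]\label{lem_converse}
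Let $g$ be a Boolean polynomial of weight $\delta\geq1$ and degree at
most $n-\delta$. Then $g$ is associated with a polynomial $f$ of degree
at most $\delta/2$.
\end{lemma}
\begin{IEEEproof}
The polynomial $g$ has $n-\delta$ zeros in $\F$, so it divides $G$. The
quotient $Z=G/g$ has degree $\delta$, and its roots are the points where
$g=1$. From $g'Z+gZ'=1$ we get $Z'=1$ at these $\delta$ points. Since
$\deg Z'<\delta$, we have $Z'=1$ identically. Thus $Z+x$ has zero
derivative and is a square $f^2$.
\end{IEEEproof}

\begin{theorem}[Structure of Close Codewords]\label{theo_structure}
Let $m\geq26$. Every $f\in\F[x]$ with $\deg f\leq n/4$ and
$\agr(f,\sw)\geq n/2-n^{5/8}$ is associated with a quadratic Boolean
polynomial.
\end{theorem}
\begin{IEEEproof}
Proposition~\ref{prop_KE} applies with $s=n^{5/8}$.
Squaring~\eqref{eq_KE} gives $G+Z_f=(f')^2Z_f^2$. Hence $gZ_f=G$ for
\begin{equation*}
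g=1+(f')^2Z_f .
\end{equation*}
This polynomial equals $1$ at the roots of $Z_f$ and vanishes on the
rest of $\F$. So it is Boolean and associated with $f$.
By~\eqref{eq_wt}, $\deg g\leq n/2+n^{5/8}$.

Suppose that an exponent of $g$ has at least three nonzero digits. Two
of them are at cyclic distance at most $m/3$. By~\eqref{eq_rot}, $g$
then has an exponent of size at least $2^{m-1}+2^{2m/3-1}$. For $m>24$,
this exceeds $n/2+n^{5/8}$, a contradiction.
\end{IEEEproof}

\subsection{Example: The $\RS{16}{4}$ Code over $\GF{16}$}
Here $\tGS\approx9.07$. The polynomial $g=1+x^5+x^{10}$ is Boolean and
quadratic, and it has weight $6$. We have $G/g=x^6+x$, so $g$ is
associated with $f=x^3$. The Key Equation reads $x^8+x^3=x^2(x^6+x)$.
The codeword of $f$ lies at distance $10$ from $\sw$, one error beyond
the reach of the Guruswami--Sudan algorithm. At the ten error positions,
$\alpha^5$ is a primitive cube root of unity. Hence
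$Z_f(\alpha)=\alpha^{-4}=1/g'(\alpha)$, as Lemma~\ref{lem_values}
states.

\section{A Large Family of Close Codewords}\label{sec_family}

In this section and the next, $e$ is an integer with
$128\leq e\leq m/8$, and
\begin{equation}\label{eq_param}
t=h-e,\qquad \delta=2^{m-1}-2^{m-1-t},\qquad \ell=\lfloor e/32\rfloor .
\end{equation}
Note that $t\geq3m/8$ and $\ell\geq4$.

\subsection{Construction from Subspaces of the Subfield}
Let $\mathcal Q$ be the binary vector space of quadratic Boolean
polynomials of degree at most $n-\delta=2^{m-1}+2^{m-1-t}$. It contains
all affine functions, since these have degree at most $n/2$.

\begin{lemma}[Minimum Rank]\label{lem_minrank}
If $g\in\mathcal Q$ and $B_g\neq0$, then $B_g$ has rank at least $2t$.
\end{lemma}
\begin{IEEEproof}
Let the rank be $2\rho>0$. By Q1, $\mathcal Q$ contains a nonzero
polynomial of weight $2^{m-1}-2^{m-1-\rho}$. It has at most $n-\delta$
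zeros, so its weight is at least $\delta$. Hence $\rho\geq t$.
\end{IEEEproof}

We now construct many members of rank exactly $2t$. Fix a decomposition
$\K=X\oplus Y$ with $\dim X=e$. For a linear map $\mu:X\to Y$, let
$W_\mu=\{v+\mu(v):v\in X\}$ be its graph. The subspace polynomial
\begin{equation*}
P_\mu(x)=\prod_{w\in W_\mu}(x-w)=\sum_{i=0}^{e}a_ix^{2^i}
\end{equation*}
has coefficients in $\K$ and defines a linear map with kernel $W_\mu$.
We define
\begin{equation*}
H_\mu(\alpha)=\Tr_\K\big(P_\mu(\alpha)^{2^h+1}\big),\qquad\alpha\in\F,
\end{equation*}
and denote the polar form of $H_\mu$ by $B_\mu$. This is a variant of
the construction in~\cite{AGG}. Choosing the kernel inside $\K$ makes
the isotropy condition required there unnecessary.

\begin{proposition}[Forms of Minimum Rank]\label{prop_family}
For every $\mu$, we have $H_\mu\in\mathcal Q$, and $B_\mu$ has rank
$2t$. Any given form equals $B_\mu$ for at most a fraction $2^{-em/8}$
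of the maps $\mu$.
\end{proposition}
\begin{IEEEproof}
Write $P=P_\mu$. The exponents of $H_\mu$ are rotations of the numbers
$2^i+2^{h+j}$ with $0\leq i,j\leq e$. The two nonzero digits are at
cyclic distance at least $h-e=t$. So every exponent is at most
$2^{m-1}+2^{m-1-t}$, and $H_\mu\in\mathcal Q$.

We have $B_\mu(v,w)=\langle P(v),P(w)\rangle$, where
$\langle a,b\rangle=\Tr(ab^{2^h})$. This pairing is nondegenerate on
$\F$ and vanishes on $\K\times\K$. Hence $\K^\perp=\K$.

We claim that $\K\subseteq P(\F)$. Let $a\in\K$, and let $\xi$ be a root
of $P(x)+a$ in the algebraic closure. For $\omega=\xi^{2^h}+\xi$, we get
$P(\omega)=a^{2^h}+a=0$. So $\omega\in W_\mu\subseteq\K$, and
$\xi^{2^m}+\xi=\omega^{2^h}+\omega=0$. Thus $\xi\in\F$, which proves the
claim.

It follows that $P(\F)^\perp\subseteq\K\subseteq P(\F)$. The space
$P(\F)^\perp$ has dimension $e$, and the radical of $B_\mu$ is its
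preimage under $P$. So the radical has dimension $2e$, and the rank is
$m-2e=2t$.

The radical contains $W_\mu$. A space of dimension $2e$ has at most
$2^{2e^2}$ subspaces of dimension $e$, whereas there are $2^{e(h-e)}$
maps $\mu$. The fraction in question is therefore at most
$2^{-e(h-3e)}\leq2^{-em/8}$.
\end{IEEEproof}

By Q1, $B_\mu$ is the polar form of a function
\begin{equation*}
g_\mu=\sum_{i=1}^t\lambda_i\lambda_{t+i}.
\end{equation*}
We compute the $\lambda_i$ from $B_\mu$ by a fixed deterministic
procedure, so that $g_\mu$ depends only on $B_\mu$. The function $g_\mu$
lies in $\mathcal Q$ and has weight $\delta$. By
Lemma~\ref{lem_converse}, it is associated with a polynomial of degree
at most $\delta/2$.

The function $g_\mu$ vanishes on the space
$\{\lambda_1=\dots=\lambda_t=0\}$ of dimension $m-t$. Inside this space
we fix, again deterministically, a vector $w_\mu$ with
$\lambda_{t+1}(w_\mu)=1$ and a subspace $V_\mu\ni w_\mu$ of dimension
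$\ell$. The vector $w_\mu$ is not in the radical of $B_\mu$.

\begin{definition}[Consistency]
A quadratic Boolean polynomial $g$ is \emph{consistent with $\mu$} if
$g(\alpha)=0$ and $g'(\alpha)=g_\mu'(\alpha)$ for all $\alpha\in V_\mu$.
The set of all functions $g_{\tilde\mu}$ that are consistent with $\mu$
is denoted by $\mathcal G_\mu$.
\end{definition}

\begin{lemma}[Many Consistent Functions]\label{lem_class}
For at least three quarters of the maps $\mu$, we have
$|\mathcal G_\mu|\geq2^{em/32}$.
\end{lemma}
\begin{IEEEproof}
Label $\mu$ with a basis of $V_\mu$ and with the values of $g_\mu'$ at
zero and on this basis. There are at most $L=2^{(2\ell+1)m}$ labels.
Since derivatives are affine, $g_{\tilde\mu}\in\mathcal G_\mu$ whenever
$\tilde\mu$ and $\mu$ have the same label. At most a quarter of all maps
have a label that is shared by less than a fraction $1/(4L)$ of the
maps. For every other $\mu$, Proposition~\ref{prop_family} gives
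\begin{equation*}
|\mathcal G_\mu|\geq\frac{2^{em/8}}{4L}\geq2^{em/16-m-2}\geq2^{em/32}.
\end{equation*}
\end{IEEEproof}

\subsection{Restriction to a Random Affine Subspace}
Let $\mathcal P_u$ be the space of quadratic functions on $\F_2^u$, and
let $d_u=1+u(u+1)/2$ be its dimension. We assume
\begin{equation}\label{eq_u}
u\geq2,\qquad u^2\leq em/32 .
\end{equation}
Then $d_u\leq em/32$ and $u\leq m/16$, and hence $t\geq2u+4$. Let
$\Gamma\subset\F$ be an affine hyperplane, and let
$\varphi:\F_2^u\to\Gamma$ be a uniformly random affine map.

\begin{lemma}[Vanishing Probability]\label{lem_vanish}
If $g$ is quadratic and $B_g$ has rank at least $2t$, then
$\Pr[g\circ\varphi=0]\leq2\cdot2^{-d_u}$.
\end{lemma}
\begin{IEEEproof}
Write $\Gamma=\alpha_0+\Gamma_0$, where $\Gamma_0$ is a subspace. With
$p_0=1$, we have
\begin{equation*}
\varphi(p_1,\dots,p_u)=\alpha_0+\sum_{i=0}^up_iz_i,
\end{equation*}
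where $z_0,\dots,z_u$ are independent and uniform in $\Gamma_0$. The
restriction $B$ of $B_g$ to $\Gamma_0$ has rank at least $2t-2$. By the
orthogonality of characters,
\begin{equation}\label{eq_fourier}
\Pr[g\circ\varphi=0]=2^{-d_u}\sum_{\chi}\mathbb E\,(-1)^{\chi(g\circ\varphi)},
\end{equation}
where $\chi$ runs over the linear functionals on $\mathcal P_u$.

Each $\chi$ is a sum of evaluations at points of $\F_2^u$. Therefore
$\chi(g\circ\varphi)$ is a quadratic function of $(z_0,\dots,z_u)$. Its
polar form is the tensor product $\mathbf C\otimes B$, where
\begin{equation*}
\mathbf C=\big(\chi(p_ip_j)\big)_{0\leq i,j\leq u}.
\end{equation*}
The products $p_ip_j$ span $\mathcal P_u$, so $\mathbf C$ determines
$\chi$. If $\mathbf C$ has rank $\kappa$, then $\mathbf C\otimes B$ has
rank at least $\kappa(2t-2)$. By Q2, the corresponding term
in~\eqref{eq_fourier} is at most $2^{-\kappa(t-1)}$. At most
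$2^{2\kappa(u+1)}$ matrices have rank $\kappa$. So the terms with
$\chi\neq0$ contribute at most
\begin{equation*}
\sum_{\kappa\geq1}2^{-\kappa(t-2u-3)}\leq1,
\end{equation*}
and the term with $\chi=0$ contributes $1$.
\end{IEEEproof}

We combine this bound with the collision argument of the leftover hash
lemma~\cite{ILL}.

\begin{proposition}[Covering]\label{prop_cover}
Suppose that $|\mathcal G_\mu|\geq2^{em/32}$. Let $q\in\mathcal P_u$ be
uniformly random and independent of $\varphi$. With probability at least
$1/3$, some $g\in\mathcal G_\mu$ satisfies $g\circ\varphi=q$.
\end{proposition}
\begin{IEEEproof}
Distinct members of $\mathcal G_\mu$ have distinct polar forms. By
Lemma~\ref{lem_minrank}, Lemma~\ref{lem_vanish} applies to their sum.
For fixed $\varphi$, let $\pi(\varphi)$ be the probability that two
independent uniform members $g,\tilde g$ of $\mathcal G_\mu$ satisfy
$g\circ\varphi=\tilde g\circ\varphi$. Then
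\begin{equation*}
\mathbb E\,\pi(\varphi)\leq\frac1{|\mathcal G_\mu|}+2\cdot2^{-d_u}\leq3\cdot2^{-d_u}.
\end{equation*}
By the Cauchy--Schwarz inequality, the set
$\{g\circ\varphi:g\in\mathcal G_\mu\}$ has at least $1/\pi(\varphi)$
elements. By convexity, its expected size is at least $2^{d_u}/3$.
\end{IEEEproof}

\section{Reduction to the Decoding of Full-Length Codes}\label{sec_full}

\subsection{From Satisfiability to Quadratic Fitting}
We use the following intermediate problem.

\begin{problem}[Quadratic Fitting]\label{prob_QF}
Let a list of pairs $(\mathbf p_j,b_j)\in\F_2^u\times\F_2$, $j\in[J]$,
and an integer $0\leq\nu\leq J$ be given. Repetitions are allowed.
Decide whether some $q\in\mathcal P_u$ violates at most $\nu$ of the
equations $q(\mathbf p_j)=b_j$.
\end{problem}

Problems of this kind are known to be NP-hard~\cite{GKS}. We need a
reduction that stores $N$ Boolean variables in only $O(\sqrt N)$
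dimensions. It arranges the formula in a grid by greedy coloring, a
device familiar from other ETH-based lower bounds
(e.g.,~\cite{Cygan}).

\begin{proposition}[Grid Encoding]\label{prop_grid}
A sparse formula with $N$ variables can be transformed in polynomial
time into an equivalent instance of Problem~\ref{prob_QF} with
$u=10\lceil\sqrt N\rceil+7$ and $J=O(N^2)$.
\end{proposition}
\begin{IEEEproof}
Let $a=\lceil\sqrt N\rceil$, and let $C\leq3N$ be the number of clauses.
We assign to each variable $x_i$ a column $\col(i)\in[a+7]$. Variables
that share a clause get different columns, and each column gets at most
$a$ variables. This can be done greedily, since at each step at most six
columns are blocked by a shared clause and at most $a$ columns are full.

Two clauses \emph{conflict} if they contain variables of the same
column. A clause conflicts with fewer than $9a$ others. So we can
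greedily assign to each clause a row in $[9a]$, such that conflicting
clauses get different rows. A clause and a variable in it determine a
cell of the grid, and different such pairs determine different cells.

We write the points of $\F_2^u$ as
$(\mathbf v,\mathbf w)\in\F_2^{9a}\times\F_2^{a+7}$, and we denote unit
vectors by $\mathbf 1_i$. There are three types of equations.
\begin{enumerate}
\item For each variable $x_i$ and any two clauses that contain it, with
rows $\rho$ and $\tilde\rho$, we take
\begin{equation*}
q(\mathbf 1_\rho+\mathbf 1_{\tilde\rho},\mathbf 1_{\col(i)})=0 .
\end{equation*}
\item We write each clause with exactly three literals
$x_{i_\kappa}+\eta_\kappa$, where $\kappa\in[3]$ and
$\eta_\kappa\in\F_2$, repeating a literal if necessary. Let $\rho$ be
its row. For each of the seven nonempty sets $I\subseteq[3]$, we take
\begin{equation*}
q\Big(\mathbf 1_\rho,\sum_{\kappa\in I}\mathbf 1_{\col(i_\kappa)}\Big)=1+\sum_{\kappa\in I}\eta_\kappa .
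\end{equation*}
\item We take $q(\mathbf 0,\mathbf 0)=0$. For every point
$(\mathbf v,\mathbf w)$ used above, we also take
$q(\mathbf v,\mathbf 0)=0$ and $q(\mathbf 0,\mathbf w)=0$.
\end{enumerate}
We set $\nu=3C$ and list each equation of types 1 and 3 exactly $\nu+1$
times. Then $J=O(N^2)$.

Suppose that $q$ violates at most $\nu$ equations. Then it satisfies all
those of types 1 and 3. Let $\mathbf M$ be the matrix of the
coefficients of the monomials $v_iw_j$ in $q$. By type 3,
$q(\mathbf v,\mathbf w)=\mathbf v^T\mathbf M\mathbf w$ at all points of
types 1 and 2. By type 1, all cells of one variable carry the same entry
of $\mathbf M$, which defines a truth assignment. The seven equations of
a clause state that each nonempty sum of its literals is $1$. Exactly
three of them fail if the clause is satisfied, and all seven fail
otherwise. Since $\nu=3C$, every clause is satisfied.

Conversely, write a satisfying assignment into the cells of
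$\mathbf M$, with zeros in the unused cells. Then
$q=\mathbf v^T\mathbf M\mathbf w$ violates exactly $3C$ equations.
\end{IEEEproof}

\subsection{Construction of the Received Word}
We consider the full-length code $\RS{n}{k}$ over $\F$ and the radius
$\tau=n-A$, where
\begin{equation}\label{eq_code}
k=\delta/2+1,\qquad A=\delta+2^\ell-2^{\ell-4}.
\end{equation}
These parameters depend only on $m$ and $e$. We have
$\sqrt{n\delta/2}\leq(n/2+\delta)/2$ and $A\geq\delta$. Hence
\begin{equation}\label{eq_excess}
\tau-\tGS\leq\frac{n/2-\delta}{2}=2^{e-2}\sqrt n .
\end{equation}

Algorithm~\ref{alg} changes $\sw$ in two places. The symbols on a
subspace $V$ reward a codeword whose associated function is consistent
with a chosen map $\mu$. In addition, one symbol $\beta_j$ is spoiled
for each equation. A consistent codeword loses this position exactly
when it violates the equation.

\begin{algorithm}[t]
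\caption{Reduction of Problem~\ref{prob_QF} to Problem~\ref{prob_BDD}}
\label{alg}
\KwIn{An instance of Problem~\ref{prob_QF} that satisfies \eqref{eq_u} and $J\leq2^{\ell-4}$}
\KwOut{A received word $\rw\in\F^n$}
\BlankLine
Append $2^{\ell-4}-\nu$ copies each of $(\mathbf 0,0)$ and $(\mathbf 0,1)$ to the list, update $J$, and set $\nu\leftarrow2^{\ell-4}$\nllabel{l_pad}\;
Draw a linear map $\mu:X\to Y$ uniformly\;
$(g_0,B_0,V,w_0)\leftarrow(g_\mu,B_\mu,V_\mu,w_\mu)$\;
$\Gamma\leftarrow\{\alpha\in\F:B_0(w_0,\alpha)=1\}$\;
Draw an affine map $\varphi:\F_2^u\to\Gamma$ and a function $q_0\in\mathcal P_u$, uniformly and independently\;
\For{$j\in[J]$}{
Choose $w\in V$ with $B_0(w,\varphi(\mathbf p_j))=b_j+q_0(\mathbf p_j)$ and $\varphi(\mathbf p_j)+w\notin\{\beta_1,\dots,\beta_{j-1}\}$\nllabel{l_choose}\;
$\beta_j\leftarrow\varphi(\mathbf p_j)+w$\;
}
Choose $\theta\in\F\setminus\{0\}$ with $\Tr(w_0\theta)=\Tr(w_0\,g_0'(0))$\;
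Define $\rw$ by the first two columns of Table~\ref{tb}\;
\end{algorithm}

\begin{table}[t]
\renewcommand{\arraystretch}{1.3}
\centering
\caption{The received word $\rw$, and the condition under which a polynomial $f$ associated with $g$ agrees with it.}
\label{tb}
\begin{tabular}{ccc}
\hline
\textbf{Position $\alpha$} & \textbf{$r_\alpha^2+\alpha$} & \textbf{$f(\alpha)=r_\alpha$ if and only if}\\
\hline\hline
$\alpha\in V$ & $1/g_0'(\alpha)$ & $g(\alpha)=0$ and $g'(\alpha)=g_0'(\alpha)$\\
$\alpha=\beta_j$ & $1/\theta$ & $g(\alpha)=0$ and $g'(\alpha)=\theta$\\
all others & $0$ & $g(\alpha)=1$\\
\hline
\end{tabular}
\end{table}

Let us check that all steps are well defined. Line~\ref{l_pad} does not
change the answer, because every function violates exactly one equation
of each appended pair. Afterwards, $J<2^{\ell-2}$. The linear form
$w\mapsto B_0(w,\varphi(\mathbf p_j))$ takes the value $1$ at $w_0$. So
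$2^{\ell-1}>J$ elements of $V$ satisfy the first condition in
Line~\ref{l_choose}, and a choice is always possible. Since $g_0$
vanishes on $V$, the form $B_0$ vanishes on $V\times V$. Hence
\begin{equation}\label{eq_beta}
B_0(w_0,\beta_j)=1,
\end{equation}
and $\beta_j\notin V$. By Lemma~\ref{lem_values}, $g_0'$ has no zero on
$V$. The same lemma gives the third column of Table~\ref{tb}.

\begin{proposition}[Agreement with the Received Word]\label{prop_agr}
Let $f$ be associated with a quadratic Boolean polynomial $g$.
\begin{enumerate}
\item If $g$ is consistent with $\mu$, then
\begin{equation*}
\agr(f,\rw)=\wt(g)+2^\ell-\nu(g),
\end{equation*}
where $\nu(g)$ is the number of equations violated by
$g\circ\varphi+q_0$.
\item Otherwise, $\agr(f,\rw)\leq\wt(g)+2^{\ell-1}+J$.
\end{enumerate}
\end{proposition}
\begin{IEEEproof}
Let $g$ be consistent. Then $f$ agrees with $\rw$ on all of $V$, and $g$
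has no ones there. By~\eqref{eq_polar}, $B_g(w,\cdot)=B_0(w,\cdot)$ for
all $w\in V$. Thus $g(\alpha+w)=g(\alpha)+B_0(w,\alpha)$ for
$\alpha\in\F$ and $w\in V$. With Line~\ref{l_choose}, we obtain
\begin{equation*}
g(\beta_j)=g(\varphi(\mathbf p_j))+q_0(\mathbf p_j)+b_j .
\end{equation*}
So $g$ has exactly $\nu(g)$ ones among the positions $\beta_j$.
Furthermore, \eqref{eq_polar} and~\eqref{eq_beta} give
\begin{align*}
\Tr(w_0\,g'(\beta_j))&=B_g(\beta_j,w_0)+\Tr(w_0\,g'(0))\\
&=1+\Tr(w_0\theta).
\end{align*}
Hence $g'(\beta_j)\neq\theta$, and $f$ never agrees with $\rw$ at a
position $\beta_j$. The first claim follows from Table~\ref{tb}.

Now let $g$ be inconsistent. The positions $\beta_j$ contribute at most
$J$ agreements. If the affine maps $g'$ and $g_0'$ differ on $V$, they
coincide on at most half of $V$, and the bound follows. If they are
equal on $V$, then $g$ is nonzero on $V$. By Q3, it has
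$\omega\geq2^{\ell-2}$ ones there. Then $V$ contributes $2^\ell-\omega$
agreements, and the unchanged positions contribute at most
$\wt(g)-\omega$. This gives the bound again.
\end{IEEEproof}

\begin{theorem}[Algorithm~\ref{alg}]\label{theo_alg}
Algorithm~\ref{alg} runs in time polynomial in $n$. If the instance of
Problem~\ref{prob_QF} has no solution, then no codeword of $\RS{n}{k}$
lies within distance $\tau$ of $\rw$. If it has a solution, then such a
codeword exists with probability at least $1/4$.
\end{theorem}
\begin{IEEEproof}
Every step consists of linear algebra, interpolation or a search through
$\F$. This gives the running time.

Suppose that $\deg f\leq\delta/2$ and $\agr(f,\rw)\geq A$. The words
$\rw$ and $\sw$ differ in $2^\ell+J$ positions. Hence
\begin{equation*}
\agr(f,\sw)\geq\delta-2^\ell\geq n/2-2^{h+e}\geq n/2-n^{5/8}.
\end{equation*}
By Theorem~\ref{theo_structure}, $f$ is associated with a quadratic $g$.
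By~\eqref{eq_wt}, $\wt(g)\leq\delta$. Since
$\delta+2^{\ell-1}+J<A$, Proposition~\ref{prop_agr} shows that $g$ is
consistent and that $\nu(g)\leq2^{\ell-4}=\nu$. So $g\circ\varphi+q_0$
solves the instance.

Conversely, let $q$ be a solution. With probability at least $3/4$, the
map $\mu$ satisfies the bound of Lemma~\ref{lem_class}. Fix such a
$\mu$. The function $q+q_0$ is uniform in $\mathcal P_u$ and independent
of $\varphi$. By Proposition~\ref{prop_cover}, with probability at least
$1/3$ some $g\in\mathcal G_\mu$ satisfies $g\circ\varphi+q_0=q$. This
$g$ has weight $\delta$ and is associated with a polynomial $f$ of
degree at most $\delta/2$. By Proposition~\ref{prop_agr},
$\agr(f,\rw)\geq A$.
\end{IEEEproof}

\subsection{The Lower Bound}
We call an integer function $e=e(m)$ \emph{admissible} if it is
computable in time polynomial in $m$ and if, for all large even $m$,
\begin{equation*}
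160\log_2m\leq e(m)\leq m/8,\qquad e(m+2)\leq2e(m).
\end{equation*}

\begin{theorem}[Full-Length Codes]\label{theo_full}
Assume Hypothesis~\ref{hyp}, and let $e$ be admissible. For large even
$m$, consider the full-length code $\RS{n}{k}$ over $\GF{2^m}$ and the
radius $\tau$ given by~\eqref{eq_param} and~\eqref{eq_code}. They
satisfy
\begin{equation*}
k=n/4-2^{e-2}\sqrt n+1,\qquad\tau\leq\tGS+2^{e-2}\sqrt n .
\end{equation*}
There is a constant $c>0$ such that no algorithm solves
Problem~\ref{prob_BDD} for these codes and radii in time $O(n^{ce})$.
\end{theorem}
\begin{IEEEproof}
The parameters follow from~\eqref{eq_code} and~\eqref{eq_excess}. Take a
sparse formula with a large number $N$ of variables.
Proposition~\ref{prop_grid} gives an instance of Problem~\ref{prob_QF}
with $u^2\leq101N$ and $J=O(N^2)$. Let $m$ be the least even integer, in
the range where the admissibility conditions hold, with
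$em\geq32\cdot101N$. Then~\eqref{eq_u} holds, and $em=O(N)$ by the
minimality of $m$. Also $N\leq m^2$ and $2^\ell\geq m^5/2$, so
$J\leq2^{\ell-4}$.

Algorithm~\ref{alg} takes time $2^{O(m)}=2^{O(N/e)}=2^{o(N)}$. A decoder
with running time $O(n^{ce})$ takes time $2^{O(cN)}$ on its output,
where the constant in the exponent is absolute. By
Theorem~\ref{theo_alg}, a constant number of repetitions decides the
formula with error probability at most $1/3$. For small $c$, this
contradicts Hypothesis~\ref{hyp}.
\end{IEEEproof}

For $e=\lfloor\gamma m\rfloor$ with a rational $0<\gamma\leq1/8$, we get
the bound $n^{\Omega(\log n)}$ at a radius of at most
$\tGS+n^{1/2+\gamma}$. For $e=\lceil160\log_2m\rceil$, we get the bound
$n^{\Omega(\log\log n)}$ at a radius of at most
$\tGS+\sqrt n\,(\log_2n)^{160}$. The constants have not been optimized,
and the statement is asymptotic.

\begin{note}\label{note_search}
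Theorem~\ref{theo_full} also applies to decoders that return one
codeword within distance $\tau$ whenever there is one, since the output
can be checked. It also excludes list decoders whose running time is
polynomial in $n$ and in the actual list size. Such a decoder would
recognize an empty list in polynomial time.
\end{note}

\section{Extension to Codes of Arbitrary Rate}\label{sec_rate}

The rate can be raised by adding common roots to all codewords, as
in~\cite{Zhu}, and lowered by adding positions that carry only noise.
For a bound on the list size, it is enough that old codewords survive. A
reduction must also ensure that no new ones appear.

Let $\F\subset\F_{n^2}\subset\F_{n^4}$. Split $\F_{n^2}\setminus\F$ into
two halves $\mathcal T$ and $\overline{\mathcal T}$ that are exchanged
by conjugation over $\F$. For a finite set $\mathcal S$, put
$\Pi_{\mathcal S}(x)=\prod_{\zeta\in\mathcal S}(x-\zeta)$.

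Let $\rw\in\F^n$, and let $k<A\leq n$ and $\Delta=A-k$. Given integers
$z\geq0$ and $\tilde n\geq n+z$, we choose
\begin{itemize}
\item a uniformly random sequence $\mathcal Z$ of $z$ distinct elements
of $\mathcal T$, and
\item a fixed set $\mathcal N\subset\overline{\mathcal T}$ of size
$\tilde n-n-z$.
\end{itemize}
We define a word $\tilde\rw$ over $\F_{n^4}$ on the locators
$\F\cup\mathcal Z\cup\mathcal N$. We put
$\tilde r_\alpha=\Pi_{\mathcal Z}(\alpha)r_\alpha$ on $\F$ and
$\tilde r_\alpha=0$ on $\mathcal Z$. On $\mathcal N$, the symbols are
independent and uniform in $\F_{n^4}\setminus\F_{n^2}$.

\begin{proposition}[Padding]\label{prop_pad}
Let $\tilde n=O(n)$ and $\Delta=\Omega(n)$. If some $f\in\F[x]$ of
degree less than $k$ has $\agr(f,\rw)\geq A$, then some
$\tilde f\in\F_{n^4}[x]$ of degree less than $k+z$ has
$\agr(\tilde f,\tilde\rw)\geq A+z$. If there is no such $f$, then with
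probability $1-o(1)$ there is no such $\tilde f$.
\end{proposition}
\begin{IEEEproof}
For the first claim, take $\tilde f=\Pi_{\mathcal Z}f$. For the second,
let $\tilde f$ have degree less than $k+z$ and at least $A+z$
agreements. We recover $f$ outside of two unlikely events.

The first event is that some such $\tilde f$ has at least $\Delta$
agreements in $\mathcal N$. Fix a set of $A+z$ positions, and remove
from it $\Delta$ positions of $\mathcal N$. The remaining $k+z$ symbols
determine $\tilde f$, and the removed symbols match it with probability
at most $n^{-\Delta}$. So the event has probability at most
$2^{\tilde n}n^{-\Delta}=o(1)$. Outside of it, $\tilde f$ has at least
$k+z$ agreements in $\F\cup\mathcal Z$. Hence $\tilde f\in\F_{n^2}[x]$,
and $\tilde f$ has no agreement in $\mathcal N$ at all.

Let $\mathcal S$ be the set of points of $\mathcal Z$ at which
$\tilde f\neq0$, and let $\sigma=|\mathcal S|$. Then
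$\tilde f=\Pi_{\mathcal Z\setminus\mathcal S}\cdot E$, where
$\deg E<k+\sigma$ and $E$ has no zero in $\mathcal S$. Moreover,
\begin{equation}\label{eq_rational}
E(\alpha)=r_\alpha\,\Pi_{\mathcal S}(\alpha),\qquad\alpha\in\mathcal I,
\end{equation}
for a set $\mathcal I\subseteq\F$ of size $A+\sigma$. If $\sigma=0$,
then $E$ has coefficients in $\F$, and we can take $f=E$.

Suppose that $1\leq\sigma\leq\Delta$. Let a bar denote conjugation of
the coefficients over $\F$. By~\eqref{eq_rational}, the polynomial
$E\,\overline\Pi_{\mathcal S}-\overline E\,\Pi_{\mathcal S}$ vanishes on
$\mathcal I$. Its degree is less than $k+2\sigma\leq|\mathcal I|$, so it
is zero. Evaluating it at $\zeta\in\mathcal S$ gives
$\overline\Pi_{\mathcal S}(\zeta)=0$. This is impossible, because the
roots of $\overline\Pi_{\mathcal S}$ lie in $\overline{\mathcal T}$.

The second event is that a solution with $\sigma>\Delta$ exists. Fix
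$\mathcal I$ and the indices of $\mathcal S$ in the sequence
$\mathcal Z$. Let $\mathcal S_1$ consist of the last $\Delta$ points of
$\mathcal S$, and condition on all other points of $\mathcal Z$.
By~\eqref{eq_rational}, the fraction $E/\Pi_{\mathcal S_1}$ has
prescribed values on $\mathcal I$. Its numerator has degree less than
$k+\sigma$, its denominator has degree $\Delta$, and
$|\mathcal I|=k+\sigma+\Delta$. At most one rational function has these
properties, and $\mathcal S_1$ is its set of poles. However,
$\mathcal S_1$ is a uniform $\Delta$-subset of a set of at least $n^2/4$
points. It equals a given set with probability at most
$(4\Delta/n^2)^\Delta\leq(4/n)^\Delta$. There are at most $2^{n+z}$
choices of $\mathcal I$ and of the indices, so the second event has
probability $o(1)$.
\end{IEEEproof}

\begin{theorem}[Codes of Arbitrary Rate]\label{theo_rate}
Assume Hypothesis~\ref{hyp}. Let $R\in(0,1)$ and $\varepsilon$ be
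rational, with
\begin{equation*}
0<\varepsilon<\min\{R,\,(1-R)/3\}.
\end{equation*}
Consider Reed--Solomon codes of length $\tilde n$ and dimension
$\lfloor R\tilde n\rfloor$ over fields of characteristic two and size at
most $\tilde n^4$, with the locators given as part of the input. There
is a constant $c>0$ such that no algorithm solves
Problem~\ref{prob_BDD} for these codes and the radius
$\tilde n-\lfloor R\tilde n\rfloor-\lfloor\varepsilon\tilde n\rfloor$ in
time $O(\tilde n^{c\log\tilde n})$.
\end{theorem}
\begin{IEEEproof}
Take the codes of Theorem~\ref{theo_full} with $e=\lfloor m/8\rfloor$.
Both $k$ and $\Delta=A-k$ are $n/4+o(n)$. Let
$\tilde n=\lceil\Delta/\varepsilon\rceil$ and
$z=\lfloor R\tilde n\rfloor-k$. Then
$\lfloor\varepsilon\tilde n\rfloor=\Delta$, and
\begin{align*}
z&=\Big(\frac R\varepsilon-1\Big)\frac n4+o(n),\\
\tilde n-n-z&=\Big(\frac{1-R}\varepsilon-3\Big)\frac n4+o(n).
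\end{align*}
Both numbers are positive for large $n$. The padded instance has
dimension $\lfloor R\tilde n\rfloor$, required agreement
$\lfloor R\tilde n\rfloor+\lfloor\varepsilon\tilde n\rfloor$, and field
size $n^4\leq\tilde n^4$. It is computed in polynomial time, and by
Proposition~\ref{prop_pad} it has the same answer with probability
$1-o(1)$. Since $\tilde n=\Theta(n)$, a decoder with running time
$O(\tilde n^{c\log\tilde n})$ would contradict Theorem~\ref{theo_full}
for small $c$.
\end{IEEEproof}

At $R=1/4$, the range of $\varepsilon$ in Theorem~\ref{theo_rate} covers
every relative radius strictly between the Johnson radius $1/2$ and the
capacity $3/4$. If the characteristic is greater than the dimension
instead, then the same rates, radii and field sizes admit
polynomial-time decoding~\cite{BCPZZ,Jeronimo,HKS}.

\section{Conclusion}\label{sec_conclusion}
A Key Equation for the square-root word shows that all codewords near it
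come from quadratic functions. A few changed symbols turn the search for
such a codeword into a satisfiability problem with $\Theta(\log^2n)$
variables. Under the randomized ETH, the Guruswami--Sudan radius is
therefore optimal for polynomial-time decoding of general Reed--Solomon
codes, up to $\sqrt n\,(\log n)^{O(1)}$ errors. In characteristic two,
capacity is out of reach at every rate.

Our full-length instances can be solved in time $n^{O(\log n)}$ by
trying all quadratic functions. A proof of NP-hardness at a constant gap
would thus need a different construction. We also leave open the case of
small odd characteristic, and whether the reduction can be made
deterministic.

\end{document}
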